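\documentclass[letterpaper,12pt]{article}
\usepackage{amsmath,amssymb}
\usepackage[margin=1in]{geometry}

\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lem}[theo]{Lemma}
\newtheorem{cor}[theo]{Corollary}

\def\Z{{\mathbb Z}}
\def\Q{{\mathbb Q}}
\def\R{{\mathbb R}}
\def\F{{\mathbb F}}
\def\E{{\mathbb E}}
\def\hE{\widehat{\mathbb E}}
\def\bP{{\bf P}}
\def\e{\varepsilon}
\def\ee{{\rm e}}
\def\fa{{\mathfrak a}}
\def\one{{\bf 1}}
\newcommand{\leg}[2]{\left(\frac{#1}{#2}\right)}

\title{Schinzel's Hypothesis on average:\\ the least solution and the exceptional set}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Skorobogatov and Sofos proved that 100\% of Schinzel $n$-tuples of polynomials of height at most $H$ take prime values with prescribed Legendre symbols at some $m\le(\log H)^{n+\e}$. We show that the least such $m$ has order $(\log H)^n$, and we find its limiting distribution. We bound the proportion of tuples with no such $m$ by $O(H^{-c})$, where $c>0$ is absolute. If all the degrees exceed an absolute constant, we obtain $O(H^{-1+\e})$, and the exponent $1$ is optimal.
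\end{abstract}

\section*{Introduction}

Skorobogatov and Sofos \cite{SS1} proved that Schinzel's Hypothesis (H) is true on average: almost every $n$-tuple of integer polynomials with no local obstruction takes simultaneous prime values. In \cite[Thm.~1.1]{SS2} they showed that the Legendre symbols of these primes modulo one another can be prescribed, and that the argument $m$ can be taken below $(\log H)^{n+\e}$, where $H$ bounds the coefficients. Two questions remain. How large is the least such $m$, and how many tuples have none?

In the first section we settle the first question for all degrees. The number of such $m$ in an interval of length $\lambda(\log H)^n$ follows a mixed Poisson law, see Theorem \ref{poisson}. Hence the factor $(\log H)^\e$ can be replaced by any function tending to infinity, but not by a constant, see Corollary \ref{least}. The closest earlier result is due to Kravitz, Woo and Xu \cite{KWX}, who obtained Poisson statistics for the prime values of one random polynomial in a randomly placed interval. Like them, we combine Gallagher's method of moments \cite{Ga} with Leng's bounds for Gowers norms \cite{Le}.

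The second question is treated in the last section, see Theorem \ref{exc}. The best earlier bound known to us for the proportion of tuples without prime values is $O_A((\log H)^{-A})$. It is due to Browning, Sofos and Ter\"av\"ainen \cite[Thm.~1.4]{BST} and does not include Legendre symbols. We prove the bound $O(H^{-c})$ for all degrees, an analogue of the theorem of Montgomery and Vaughan on Goldbach's problem \cite{MV}. When all the degrees exceed an absolute constant we prove the bound $O(H^{-1+\e})$. Reducible polynomials show that this exponent is optimal. For the same degrees, the proportion of tuples whose least $m$ exceeds $X$ has exact order $1/X$ throughout the range $H^\e\le X\le H^{1-\e}$. For small degrees we do not obtain the optimal exponent.

The second section constructs the weight on the primes needed for these power savings. All results are unconditional; in particular, we do not use the zero-free half-plane announced in \cite{OA}. The implied constants are ineffective because of Siegel's theorem.

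\section{The least solution}

The {\em height} $|\bP|$ of $\bP=(P_1,\ldots,P_n)\in\Z[t]^n$ is the largest absolute value of a coefficient. Let $Z_\bP(p)$ be the number of zeros of $P_1\cdots P_n$ in $\F_p$. As in \cite{SS1,SS2}, we call $\bP$ a {\em Schinzel $n$-tuple} if the $P_i$ are non-constant, have positive leading coefficients, and $Z_\bP(p)<p$ for every prime $p$.

Throughout we fix positive integers $d_1,\ldots,d_n$ and $M$, an integer $m_0$, signs $\epsilon_{ij}$ for $i<j$, and ${\bf Q}\in\Z[t]^n$ with $\deg Q_i\le d_i$ and $\gcd(Q_i(m_0),M)=1$. Implied constants may depend on these data and on $\e>0$, which is arbitrarily small and may change from line to line. {\em Absolute} constants depend on none of them. An error is {\em negligible} if it is smaller than every fixed negative power of the main parameter.

Let ${\cal S}(H)$ be the set of Schinzel $n$-tuples $\bP\equiv{\bf Q}\bmod M$ of degrees $d_1,\ldots,d_n$ with $|\bP|\le H$. A natural number $m\equiv m_0\bmod M$ is a {\em solution} for $\bP$ if $P_1(m),\ldots,P_n(m)$ are distinct odd primes greater than $|\bP|$, and
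$$\leg{P_i(m)}{P_j(m)}=\epsilon_{ij}\quad\text{for all } i<j.$$
Let $m(\bP)$ be the least solution, or $\infty$ if there is none. Put
$$\fa(p)=(1-1/p)^{-n}\big(1-Z_\bP(p)/p\big)-1.$$

To describe the limit law, choose independently for each $p\nmid M$ a uniformly random $\bP\in\F_p[t]^n$ with $\deg P_i\le d_i$, and write $\hE$ for the expectation. Then $\hE\,\fa(p)=0$. We have $\fa(p)\ll1/p$ unless some $P_i$ is zero, which has probability $O(p^{-2})$ and gives $\fa(p)=-1$. So $\sum\fa(p)$ and $\sum\fa(p)^2$ converge almost surely. Thus, almost surely,
$$\sigma=2^{-n(n-1)/2}\frac{M^{n-1}}{\varphi(M)^n}\prod_{p\nmid M}(1+\fa(p))$$
converges, and it vanishes only if one of its factors does. By \cite[\S2.3]{SS1}, the probability that $\sigma>0$ is positive and equals the density of Schinzel tuples among the $\bP\equiv{\bf Q}$ with positive leading coefficients.

\begin{theo}\label{poisson}
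Fix $\lambda,B>0$ and an integer $j\ge0$. As $H\to\infty$, uniformly for $0\le Y\le(\log H)^B$, the proportion of $\bP\in{\cal S}(H)$ with exactly $j$ solutions in $(Y,Y+\lambda(\log H)^n]$ tends to
$$\hE\Big[e^{-\lambda\sigma}\frac{(\lambda\sigma)^j}{j!}\ \Big|\ \sigma>0\Big].$$
\end{theo}

\begin{cor}\label{least}
For every $\lambda>0$ the proportion of $\bP\in{\cal S}(H)$ with $m(\bP)>\lambda(\log|\bP|)^n$ tends to $\hE[e^{-\lambda\sigma}\mid\sigma>0]>0$. If $\psi$ is any function tending to infinity, then $100\%$ of $\bP\in{\cal S}(H)$ satisfy
$$\frac{(\log|\bP|)^n}{\psi(|\bP|)}\le m(\bP)\le\psi(|\bP|)(\log|\bP|)^n,\qquad
P_i(m(\bP))\ge\frac{|\bP|(\log|\bP|)^{nd_i}}{\psi(|\bP|)}.$$
\end{cor}
{\em Proof.} Take $Y=j=0$. We have $\log|\bP|\sim\log H$ for almost all $\bP$. The limit is continuous in $\lambda$, and tends to $1$ as $\lambda\to0$ and to $0$ as $\lambda\to\infty$. Finally, outside a set of density $O(\eta)$ all leading coefficients exceed $\eta H$, and then $P_i(m)\ge\eta Hm^{d_i}/2$ for $m\ge4/\eta$. \hfill$\Box$

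\medskip

The same argument with $Y=(\log H)^{3\e/4}$ recovers \cite[Thm.~1.1]{SS2} for every $\e>0$.

\subsection*{Random polynomials}

Let $\ell\ge1$. A {\em random polynomial of type} $(h,\ell)$ is $P=P^0+MU$, where $P^0\in\Z[t]$ is given and $U=\sum_{j=0}^\ell u_jt^j$ has independent integer coefficients. The probability of $u_j=u$ is proportional to $\varpi_j(u/h)$, where $\varpi_j\ge0$ is a fixed smooth function of compact support. For $1\le m\le2h$ and all $y$ we have
\begin{equation}\label{atom}
\Pr(U(m)=y)\ll1/(hm^\ell),
\end{equation}
because $u_0,\ldots,u_{\ell-1}$ are successively determined modulo $m$, and then $u_\ell$ is determined.

Write $\ee(\alpha)=e^{2\pi i\alpha}$, $\widehat F(\alpha)=\sum_yF(y)\ee(\alpha y)$ and $\Delta_vF(y)=F(y)\overline{F(y+v)}$. For $F$ supported in $[1,6N]$ put
$$\|F\|_{U^k}^{2^k}=N^{-k-1}\sum_{y,v_1,\ldots,v_k}\Delta_{v_1}\cdots\Delta_{v_k}F(y).$$
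This is comparable to the Gowers norm on a cyclic group whose order is a large constant times $N$. In particular, $\sup|\widehat F|\ll N\|F\|_{U^3}$.

In the next two lemmas $k\ge3$, the set $I\subset[1,2x]$ consists of at least $k$ integers, and for all $m\in I$ and all possible $U$ we assume
\begin{equation}\label{hyp}
x^2\le h,\qquad 1\le P(m)\le6N,\qquad hx^\ell\le N\le Khm^{\ell-1}/x.
\end{equation}
The first lemma is a form of the generalised von Neumann inequality.

\begin{lem}\label{vN}
Let $m_1,\ldots,m_k\in I$ be distinct, let $|F_s|\le1$, and let $F_1$ be supported in $[1,6N]$. Then $\E\prod_{s=1}^kF_s(P(m_s))\ll K^{k-1}\|F_1\|_{U^{k-1}}$.
\end{lem}
{\em Proof.} For $2\le s\le k$ let $V_s$ run over the integer polynomials of degree less than $\ell$ whose coefficient of $t^{\ell-1}$ lies in $[0,h/x)$ and whose other coefficients lie in $[0,m_1)$. The integer $v_s=M(m_1-m_s)V_s(m_1)$ determines $V_s$, is $O(N)$, and takes $\gg N/K$ values.

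In the sum defining the expectation, replace $U$ by $U+\sum_s(t-m_s)V_s$ and average over the $V_s$. The shift has height $O(h)$, so only $O(h^{\ell+1})$ polynomials $U$ contribute. Write each $\varpi_j$ as a Fourier integral, and fix $U$ and the frequencies. The shifted value at $m_s$ does not depend on $V_s$. Hence the expectation is
$$\ll(K/N)^{k-1}\sup\Big|\sum_{v_2,\ldots,v_k\ll N}F_1(y+v_2+\cdots+v_k)\prod_{s=2}^kb_s({\bf v})\Big|,$$
where the supremum is over $y$ and over functions $|b_s|\le1$ with $b_s$ independent of $v_s$. Factors involving a single variable have been absorbed in the $b_s$, which is possible as $k\ge3$. Applying Cauchy--Schwarz in each variable, in a cyclic group as above, gives the lemma. \hfill$\Box$

\begin{lem}\label{legendre}
Let $P,P'$ be independent random polynomials satisfying $(\ref{hyp})$ with $N,N'$, respectively. Let $J\subset I$ with $1\le\#J\le k$. Let $a(P)$ and $b(P')$ be bounded by $1$ and vanish unless all values on $J$ of $P$, respectively $P'$, are odd primes. Then, for some $c_k>0$ depending only on $k$,
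$$\E\,a(P)b(P')\prod_{m\in J}\leg{P(m)}{P'(m)}\ll K^k\min(N,N')^{-c_k}.$$
\end{lem}
{\em Proof.} After splitting into classes modulo $4$ and using quadratic reciprocity, we can assume $N\le N'$. Let $q,q'$ run over the odd primes up to $6N'$, and let $\chi_{qq'}$ be the Jacobi symbol modulo $qq'$ restricted to $[1,6N]$. By Cauchy--Schwarz in $P$, Lemma \ref{vN} and (\ref{atom}), the square of our expectation is $O(K^{k+1}\Sigma)$, where $\Sigma=N'^{-2}\sum_{q,q'}\|\chi_{qq'}\|_{U^{k-1}}$. H\"older's inequality gives
$$\Sigma^{2^{k-1}}\ll N^{-k}\sum_{y,{\bf v}}\Big|\frac1{N'}\sum_q\leg{\Pi}{q}\Big|^2,\qquad
\Pi=\prod_{\omega\in\{0,1\}^{k-1}}(y+\omega\cdot{\bf v}),$$
where all factors of $\Pi$ lie in $[1,6N]$. At the cost of an error $O(N^{-1+\e})$ we can assume that $\omega\cdot{\bf v}\ne0$ for $\omega\ne0$, and replace $\Pi$ by its square-free part $D\le(6N)^{2^{k-1}}$.

Given ${\bf v}$ and $D$, the number $y$ is a square times a divisor of $D\prod_{\omega\ne0}\omega\cdot{\bf v}$, so it takes $O(N^{1/2+\e})$ values. The multiplicative large sieve, applied to the $2^k$-th power of the sum over $q$, gives
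$$\sum_D\Big|\frac1{N'}\sum_q\leg Dq\Big|^{2^{k+1}}\ll1.$$
Thus the $2^{k+1}$-th moment over $y$ is $O(N^{-1/2+\e})$, and H\"older's inequality finishes the proof. \hfill$\Box$

\subsection*{Proof of Theorem \ref{poisson}}

Put $L=\log H$. Take independent random polynomials $P_i=Q_i+MU_i$ of type $(H/M,d_i)$, with the $\varpi_j$ supported in $(-1,1)$, and in $(0,1)$ for the leading coefficients. Such laws approximate in total variation, as closely as we like, the uniform law on the $\bP\equiv{\bf Q}$ of height at most $H$ with positive leading coefficients.

A bounded $m$ is a solution with probability $o(1)$, so we remove all $m$ below a large constant from our interval. On the set $I$ of the remaining $m\equiv m_0\bmod M$ we have $P_i(m)>H$, and (\ref{hyp}) holds with $x$, $K$ and $N/H$ equal to suitable powers of $L$.

For functions $w_i$ supported on odd primes define
\begin{equation}\label{W}
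W({\bf y})=\prod_iw_i(y_i)\prod_{i<j}\Big(1+\epsilon_{ij}\leg{y_i}{y_j}\Big).
\end{equation}
Here we take $w_i(p)=\log p$. Let $m_1,\ldots,m_k\in I$ be distinct. Since $P_i(m)=P_j(m)$ has probability $O(1/H)$, the probability that all the $m_s$ are solutions is
\begin{equation}\label{allsol}
(1+o(1))\big(2^{n(n-1)/2}L^n\big)^{-k}\,\E\prod_sW(\bP(m_s))+O(1/H).
\end{equation}
Expand the products over $i<j$. If a term contains a symbol involving $P_i$ and $P_j$, condition on the other polynomials. Lemma \ref{legendre} then saves a power of $H$. (If $k<3$, we use both lemmas with $3$ in place of $k$.)

For the remaining term we use Leng's theorem \cite[\S5]{Le}. Put $z=\exp((\log N)^{1/10})$ and $\Lambda_z(y)=\prod_{p<z}\frac p{p-1}\one_{p\nmid y}$. Then, for all fixed $k$ and $A$, the $U^k$ norm of $\Lambda-\Lambda_z$ on $[1,N]$ is $O((\log N)^{-A})$. We may assume that all values $P_i(m)$ are at most $N$. By Lemma \ref{vN} we can replace the factors $w_i$ by $\Lambda_z$, one at a time. The tuple $\bP$ is equidistributed, with negligible error, modulo every $q\le H^{1/2}$ coprime to $M$. So the fundamental lemma of the sieve gives
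$$\E\prod_sW(\bP(m_s))=\Big(\frac M{\varphi(M)}\Big)^{nk}\prod_{p<z,\ p\nmid M}\beta_p+o(1),\qquad
\beta_p=\hE\prod_{i,s}\frac{p}{p-1}\one_{p\nmid P_i(m_s)}.$$

We average over $m_1,\ldots,m_k$. We always have $\beta_p=1+O(1/p)$. If the $m_s$ are distinct modulo $p$, then the $P_i(m_s)$ are pairwise independent and $\beta_p=1+O(p^{-2})$. So, for a constant $C'$ and large fixed $z_0$,
$$\Big|\prod_{z_0<p<z}\beta_p-1\Big|\ll\frac1{z_0}+\sum_{s<s'}\Big(\prod_{p>z_0,\ p\mid m_s-m_{s'}}(1+C'/p)-1\Big).$$
A given $r$ divides $m_s-m_{s'}\neq0$ for a proportion $O(1/r)$ of the tuples, so the right hand side has mean $O(z_0^{-1+\e})$. The product over $p\le z_0$ is periodic in the $m_s$, and its mean is $\prod\hE(1+\fa(p))^k$. Letting $z_0\to\infty$ and using (\ref{allsol}), we see that the $k$-th factorial moment of the number of solutions in $I$ tends to
$$\Big(\frac{\lambda M^{n-1}}{2^{n(n-1)/2}\varphi(M)^n}\Big)^k\prod_{p\nmid M}\hE(1+\fa(p))^k.$$

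Uniformly in $k$, the factor at $p$ is at most $(1-1/p)^{-nk}$, and it is $1+O(k^2/p^2)$ for $p>k$. By martingale convergence the limit equals $\hE(\lambda\sigma)^k$, and it is at most $O(\log2k)^{nk}$. Bonferroni's inequalities now show that the probability of exactly $j$ solutions tends to $\hE\,e^{-\lambda\sigma}(\lambda\sigma)^j/j!$. This limit does not depend on the $\varpi_j$, so it holds for the uniform law too.

If $Z_\bP(p)=p$, then $p\le\max(|\bP|,\sum d_i)$. So a tuple of large height which is not Schinzel has no solution. Removing these tuples corresponds to removing the event $\sigma=0$, and the theorem follows. \hfill$\Box$

\section{A weight on the primes}

Let $\xi_r(y)=\mu(r)c_r(y)/\varphi(r)$, where $c_r$ is the Ramanujan sum. For square-free $r$ we have $\xi_r=\prod_{p\mid r}\xi_p$, where $\xi_p(y)$ is $-1$ if $p\mid y$ and $1/(p-1)$ otherwise. We use the classical model
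$$\nu(y)=\frac M{\varphi(M)}\one_{\gcd(y,M)=1}\sum_{r\le R,\ \gcd(r,M)=1}\xi_r(y)=\sum_{r/\gcd(r,M)\le R}\xi_r(y).$$
The formula $c_r(y)=\sum_{u\mid\gcd(r,y)}u\,\mu(r/u)$ gives
\begin{equation}\label{div}
\nu(y)=\sum_{u\mid y,\ u\le MR}\lambda_u,\qquad\lambda_u\ll R^\e.
\end{equation}
Fix a smooth real function $\Phi$, supported in $[1/3,6]$ and equal to $1$ on $[1/2,3]$.

\begin{prop}\label{weight}
There is an absolute $c>0$ with the following property. Fix $\theta>0$, let $N$ be large and let $N^\theta\le R\le N^c$. Then there is a real function $w\ll N^\e$, supported on the primes in $[N/3,6N]$, such that $f(y)=w(y)-\Phi(y/N)\nu(y)$ satisfies $\|f\|_{U^3}\le R^{-c}$.
\end{prop}

We correct $\log p$ by a factor which cancels the effect of the zeros of $L$-functions; a correcting factor with a related purpose appears in Green's work \cite{Gr}. We then pass from $U^3$ to Fourier coefficients. This step starts from the frequency function of Gowers \cite{Go}, and is a degree-lowering argument in the sense of Peluse \cite{Pe}.

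\subsection*{Construction of the weight}

Put $T=R^{10}$. Consider the non-trivial zeros $\beta+i\gamma$ with $|\gamma|\le T$ of the $L$-functions of all primitive characters of conductor at most $T$. The following facts hold with absolute constants, see \cite[Thm.~14]{Bo} or \cite[\S\S1--2]{TZ}. At most one of these zeros has $\beta\ge1-c_0/\log T$. If it exists, it is a simple real zero $\beta_1$ belonging to a quadratic character $\chi_1$, and we put $\kappa=(1-\beta_1)\log T$. Otherwise we put $\kappa=1$. For $0\le s\le1$, the number of the other zeros with $\beta>s$ is $O(\kappa T^{c_1(1-s)})$. For small $c$, partial summation gives
\begin{equation}\label{zeros}
\sum_{\beta+i\gamma\ne\beta_1}N^{\beta-1}\ll\kappa\exp\Big(-\frac{c_0\log N}{2\log T}\Big).
\end{equation}
By Siegel's theorem, $1/\kappa\ll N^\e$.

Put $\vartheta(p)=\chi_1(p)p^{\beta_1-1}$ if $\chi_1$ exists and has conductor at most $R^4$, and $\vartheta=0$ otherwise. Fix a smooth compactly supported $\Psi\ge0$, equal to $1$ on $[-2,2]$, with $\sum_{j\in\Z}\Psi(v+2\pi j)=1$. Define
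$${\cal L}(F)=\frac1{2\pi}\sum_p\frac{\log p}p\cdot\frac{\Psi(\log(p/N))}{1-\vartheta(p)}F(p).$$
Let $\Omega(Y)$ be the set of functions $\omega(p)=\chi(p)(p/N)^{i\tau}$, where $\chi$ is primitive of conductor at most $Y$, and $\tau\in\Z\cap[-Y,Y]$. We claim that
\begin{equation}\label{gram}
\sum_{\omega\in\Omega(R^4)}|{\cal L}(\omega)-\one_{\omega=1}|\le1/2.
\end{equation}

If $\vartheta\ne0$, write $1/(1-\vartheta(p))=(1+\chi_1(p)p^{\beta_1-1})/(1-p^{2\beta_1-2})$. As a function of $\log(p/N)$, the factor $1/(1-p^{2\beta_1-2})$ and each of its derivatives are $O(1/\kappa)$. Apply the explicit formula to $\chi$ and to the primitive character inducing $\chi\chi_1$. For $\chi=\chi_1$, the contributions of the pole and of $\beta_1$ cancel. For $\chi=1$, they add up to
$$\frac1{2\pi}\int\Psi(v)e^{i\tau v}\,dv=\one_{\tau=0}.$$
If $\vartheta=0$, then $\beta_1$ does not occur and the pole alone gives this term. Every other zero contributes $O_j(\kappa^{-1}N^{\beta-1}(1+|\gamma+\tau|)^{-j})$ for all $j$. Prime powers, trivial zeros and zeros with $|\gamma|>T$ contribute $o(1)$ to (\ref{gram}). Summing over $\tau$ and using (\ref{zeros}), we obtain (\ref{gram}) for small absolute $c$.

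By (\ref{gram}), the matrix $({\cal L}(\omega\overline{\omega'}))$ indexed by $\Omega(R^2)$ differs from the identity by an operator of norm at most $1/2$ on $\ell^1$. Inverting it, we find $g=\sum_{\omega\in\Omega(R^2)}a_\omega\overline\omega$ with $\sum|a_\omega|\le2$ and
\begin{equation}\label{exact}
{\cal L}(g\omega)=\one_{\omega=1}\quad\text{for all }\omega\in\Omega(R^2).
\end{equation}
Taking real parts, we can assume that $g$ is real. Define
$$w(p)=\Phi(p/N)\,g(p)\,\frac{\log p}{1-\vartheta(p)}.$$

Call $\alpha$ {\em major} if $\alpha=a/q+\beta$ with $\gcd(a,q)=1$, $q\le R$ and $|\beta|\le R/N$. For such $\alpha$ let $G$ be the $2\pi$-periodisation of $Ne^v\Phi(e^v)\ee(\beta Ne^v)$. By the choice of $\Psi$ we have $\widehat w(\alpha)=2\pi{\cal L}(gF)$, where $F(p)=\ee(ap/q)G(\log(p/N))$. Expand $\ee(ap/q)$ in Dirichlet characters and $G$ in a Fourier series. The terms with $|\tau|>R^2$ are negligible, because $G^{(j)}\ll_jNR^j$. So (\ref{exact}) gives
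$$\widehat w(\alpha)=\frac{\mu(q)}{\varphi(q)}\int\Phi(y/N)\ee(\beta y)\,dy+O(1).$$
Poisson summation gives the same formula for $\Phi(y/N)\nu(y)$. Hence $\widehat f(\alpha)\ll1$ for major $\alpha$.

\subsection*{Fourier coefficients}

Let $1\le D\le R$. A function of {\em type II} is
$$y\mapsto\sum_{uv=y,\ u\le A,\ v\le B}a(u)b(v),\qquad|a|,|b|\le1,\quad AB\asymp N,\quad A,B\ge D.$$
A function of {\em type I} is $y\mapsto u\one_{u\mid y}\,b(y/u)$, where $u\le D$ and
\begin{equation}\label{typeI}
b(v)=\chi(v)v^{i\tau}\Phi_1(uv/N).
\end{equation}
Here $\chi$ is primitive of conductor $r\le R^6$, $|\tau|\le R^2$, and $\Phi_1$ is supported in $[1/3,6]$ with $\Phi_1^{(j)}\ll_j1$.

Apart from prime powers, $w$ is a combination of functions $\Lambda(y)\chi(y)y^{i\tau}\Phi_1(y/N)$ with coefficients of total size $O(N^\e)$. Apply Vaughan's identity with both parameters equal to $N^{1/3}$, and use (\ref{div}) for $\nu$. Where both variables exceed $D$, split dyadically and separate the variables by Mellin inversion. Up to an error of $\ell^1$ norm $O(N^{2/3})$, this writes $f$ as an integral of functions of types I and II against a measure of total mass $O(N^\e)$.

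Take $D=R^{1/2}$, and suppose that $\alpha$ is not major. By Dirichlet's theorem there is a reduced fraction with $|\alpha-a/q|\le q^{-2}$ and $R<q\le N/R$. Vinogradov's bilinear estimate \cite[Ch.~13]{IK} bounds the Fourier transform of a function of type II by
$$O\big(N^{1+\e}(1/A+1/B+1/q+q/N)^{1/2}\big)=O(N^{1+\e}R^{-1/4}).$$
For type I we use Poisson summation modulo $r$. At most one term is not negligible, and it is $O(N(r(1+|\tau|))^{-1/2})$ by the evaluation of Gauss sums and the second derivative test. This term is also negligible unless $\alpha$ is within $(1+|\tau|)N^{\e-1}$ of a multiple of $1/(ru)$. As $\alpha$ is not major, that forces $r(1+|\tau|)\ge R^{1/2}$. We conclude that
\begin{equation}\label{fourier}
\sup|\widehat f|\ll N^{1+\e}R^{-1/4}.
\end{equation}

\subsection*{The $U^3$ norm}

Let $\delta$ be at most a fixed negative power of $N$. We write $X\lesssim Y$ for $X\le\delta^{-O(1)}Y$ with an absolute exponent. Thus constants and divisor functions are $\lesssim1$. Let $S$ be a set of integers of absolute value $O(N)$. We call $\phi\colon S\to\R/\Z$ {\em flat} if some interval of length $1/N$ contains $\phi(s)$ for $\gtrsim N$ elements $s\in S$.

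We use a lemma of Vinogradov, in the form given in \cite[Lemma 4.5]{GT}. There is an absolute $C_1$ such that the following holds for $i\in\{1,2\}$, $0<\rho\le1/2$ and $\eta,1/A\le\rho^{C_1}$.
\begin{itemize}
\item[(V)] If a real polynomial $\alpha j^i+(\text{lower terms})$ is within $\eta$ of an integer for at least $\rho A$ integers $|j|\le2A$, then $\|q\alpha\|\le\rho^{-C_1}\eta/A^i$ for some integer $1\le q\le\rho^{-C_1}$.
\end{itemize}

\begin{lem}\label{flat}
There is an absolute $C_2$ with the following property. Let $A,B\ge\delta^{-C_2}$ with $AB\asymp N$, and let $a,b,F$ be bounded by $1$. If
$$\sum_{s\in S}\Big|\sum_{u\le A,\ v\le B}a(u)b(v)F(uv+s)\ee(\phi(s)uv)\Big|\ge\delta N^2,$$
then $\phi$ is flat.
\end{lem}
{\em Proof.} Assume $A\le B$, and put $b=0$ outside $[1,B]$. Replace the absolute values by unimodular coefficients depending on $s$. Put $y=uv+s$ and apply Cauchy--Schwarz in $(y,u)$. Call the two copies of the inner variable $v$ and $v+l$, and return to the variable $s=y-uv$. This gives
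\begin{equation}\label{cs}
\sum_{u,l}\ \sum_{s:\ s,\,s-ul\in S}\Big|\widehat{\Delta_lb}\big(u(\phi(s)-\phi(s-ul))\big)\Big|\gtrsim N^2B.
\end{equation}
By the large sieve, for each $l$ the set where $|\widehat{\Delta_lb}|\gtrsim B$ is covered by $\lesssim1$ intervals of length $1/B$. So there are numbers $\psi_l$ such that $\|u(\phi(s)-\phi(s-ul))-\psi_l\|\le1/B$ for $\gtrsim N^2$ triples $(s,u,l)$.

Write $s=s_0+lj$ and $u=j-j'$, with $1\le j\le A$, in all possible ways, and put $\phi_j=\phi(s_0+lj)$. For $\gtrsim NB$ pairs $(s_0,l)$ we obtain $\gtrsim A^2$ pairs $(j,j')\in[-A,A]^2$ with
\begin{equation}\label{fe}
\|(j-j')(\phi_j-\phi_{j'})-\psi_l\|\le1/B.
\end{equation}
Fix such a pair $(s_0,l)$, and call $j'$ a neighbour of $j$ if (\ref{fe}) holds. We claim that $\gtrsim A$ of the $\phi_j$ lie in an interval of length $1/N$.

For some small $\rho\gtrsim1$ there is a set $J$ of at least $\rho A$ values of $j$, each with at least $\rho A$ neighbours. Let $\rho^{-3}\le L\le A$, and cut $[-A,A]$ into intervals of length $L$. By Cauchy--Schwarz, each $j\in J$ has $\gg\rho^2AL$ pairs of neighbours with $\rho^3L<j''-j'\le L$. So one such pair is shared by $\gg\rho^2\#J$ elements of $J$, and we shrink $J$ to these elements. Subtracting the two relations (\ref{fe}), we see that on $J$ the function $(j''-j')\phi_j$ is within $2/B$ of an affine function of $j$ modulo $1$.

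First take $L=\rho^{-3}$. Dividing by $j''-j'$ and shrinking $J$ again, we get $\phi_j\equiv\lambda_1(j)+\eta_j$ on $J$, where $\lambda_1$ is affine and $\eta_j$ is real with $|\eta_j|\le2/B$.

Next take $L=\rho^{C_3}A$, with $C_3$ large and absolute. We get an integer $q_0\in[\rho^3L,L]$ and an affine function $\lambda_2$ with $\|q_0\eta_j-\lambda_2(j)\|\le2/B$ on $J$. Here $\#J\ge\rho^{O(1)}A$, with an exponent independent of $C_3$, and $|q_0\eta_j|\le2\rho^{C_3}$. By (V), the slope of $\lambda_2$ is within $1/(100A)$ of a fraction with denominator $q\lesssim1$. Restrict $J$ to a class modulo $q$. There $\lambda_2$ agrees modulo $1$ with a real affine function $\lambda_3$ bounded by $1/10$. Hence $|q_0\eta_j-\lambda_3(j)|\le2/B$ as real numbers. Since $q_0\gtrsim A$, there are $\alpha,\beta$ with
$$\|\phi_j-\alpha j-\beta\|\lesssim1/N\quad\text{for } j\in J,\qquad\#J\gtrsim A.$$

Some $j'$ is a neighbour of $\gtrsim A$ elements of this $J$. With $u=j-j'$, relation (\ref{fe}) gives $\|\alpha u^2+\beta'u-\psi_l\|\lesssim1/B$ for some $\beta'$ and $\gtrsim A$ values of $u$. By (V), $\|q'\alpha\|\lesssim1/(A^2B)$ for some $q'\lesssim1$. So $\phi_j$ varies by $\lesssim1/N$ on each class modulo $q'$ in $J$, and the claim follows.

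We now have $\gtrsim NBA^2$ quadruples $(s_0,l,j,j')$ with $\|\phi(s_0+lj)-\phi(s_0+lj')\|\le1/N$. Those with $l(j-j')=0$ can be discarded, as $C_2$ is large. By the divisor bound, a pair of distinct elements of $S$ arises from $\lesssim A$ quadruples. So $\|\phi(s)-\phi(s')\|\le1/N$ for $\gtrsim N^2$ pairs $(s,s')$, and $\phi$ is flat. \hfill$\Box$

\medskip

\noindent{\em Proof of Proposition} \ref{weight}. Put $\delta=R^{-c}$ and suppose that $\|f\|_{U^3}>\delta$. We have $\|f\|_{U^3}^8=N^{-4}\sum_s\int_0^1|\widehat{\Delta_sf}|^4$. By Parseval's identity there are a set $S$ of $\gtrsim N$ integers and a function $\phi$ such that
\begin{equation}\label{freq}
\Big|\sum_yf(y)f(y+s)\ee(\phi(s)y)\Big|\gtrsim N\quad\text{for all } s\in S.
\end{equation}
We show that $\phi$ is flat. Sum (\ref{freq}) over $s$ and decompose the factor $f(y)$, taking for $D$ a large absolute power of $1/\delta$. Some function of type I or II then gives a sum $\gtrsim N^2$, with an exponent independent of $D$. For type II we apply Lemma \ref{flat}, with a power of $\delta$ in place of $\delta$.

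For type I we have a single $u\lesssim1$, and $b$ is as in (\ref{typeI}). The step leading to (\ref{cs}) gives an $s\in S$ and $\gtrsim N$ values of $l$ with $s-ul\in S$ and
$$\Big|\sum_vF_l(v)\Big|\gtrsim N,\quad\text{where }F_l(v)=\Delta_lb(v)\ee(\phi_1(l)v),\quad\phi_1(l)=u(\phi(s)-\phi(s-ul)).$$
By Poisson summation, $\phi_1(l)$ is within $N^{-4/5}$ of a multiple of $1/r$. So $F_l$ is an $r$-periodic function times a smooth function with $j$-th derivative $O_j(N^{-4j/5})$. By Poisson summation again, $\sum_vF_l(pv)=p^{-1}\sum_vF_l(v)+O(1)$ for each prime $p\in[N^{1/4},2N^{1/4}]$. Hence
$$\sum_l\Big|\sum_{p,v}b(pv)\overline{b(pv+l)}\,\ee(\phi_1(l)pv)\Big|\gtrsim N^2.$$
We separate the variables in $b(pv)$ by multiplicativity and Mellin inversion. Lemma \ref{flat}, with $N/u$ in place of $N$, shows that $\phi_1$ is flat. As $u\lesssim1$, so is $\phi$.

Subdividing the interval given by flatness, we see that (\ref{freq}) holds for $\gtrsim N$ values of $s$ with $\phi(s)$ replaced by a constant $\alpha_0$. Squaring and summing over $s$ gives
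$$N^3\lesssim\int_0^1|\widehat f(\alpha+\alpha_0)|^2|\widehat f(\alpha)|^2\,d\alpha\lesssim N\sup|\widehat f|^2.$$
This contradicts (\ref{fourier}) if $c$ is small enough. \hfill$\Box$

\section{The exceptional set}

Let $E(X,H)$ be the proportion of $\bP\in{\cal S}(H)$ with $m(\bP)>X$, and let $E(H)$ be the proportion with no solution at all.

\begin{theo}\label{exc}
There is an absolute constant $C_0$ such that the following holds for every $\e>0$ and all large $H$.
\begin{itemize}
\item[\rm(i)] If $\min d_i\ge C_0$, then $E(X,H)\ll X^{-1}+H^\e(X^{-2}+H^{-1})$ for all $X\ge1$. In particular, $E(H)\le E(H,H)\ll H^{-1+\e}$.
\item[\rm(ii)] For arbitrary degrees, $E(X,H)\ll H^\e/X$ for $1\le X\le H^{1/C_0}$. In particular, $E(H)\ll H^{-1/C_0+\e}$.
\item[\rm(iii)] For arbitrary degrees, $E(X,H)\gg1/X$ for $1\le X\le H^{1-\e}$. If $M=1$ and $\max d_i\ge2$, then $E(H)\gg1/H$.
\end{itemize}
\end{theo}

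For Schinzel tuples we have $\fa(p)\ll1/p$, with a constant depending only on the degrees. Choose $p_0\ge\sum d_i$ so that $|\fa(p)|\le p^{-7/8}$ for all such tuples and all $p>p_0$, and so that $\sum_{v>p_0}v^{-7/4}\le1/2$.

\medskip

\noindent{\em Proof of} (iii). If the leading coefficient of $P_1$ lies in $[1,H/(2X)]$ and its other coefficients lie in $[-H,-H/2]$, then $P_1(m)\le0$ for $1\le m\le X$. For the second statement assume $d_1\ge2$. If $P_1=(t+1)G$, where $G$ has coefficients in $[1,H/2]$, then $P_1(m)$ is composite for all $m\ge1$. These two families have densities $\gg1/X$ and $\gg1/H$.

In each family impose $P_i(0)\equiv1\bmod p$ for the primes $p\le p_0$ not dividing $M$, and require that no $P_i$ vanishes modulo a larger prime. The resulting tuples are Schinzel. They form a positive proportion of the family, by the usual sieve for coprime pairs of integers. \hfill$\Box$

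\subsection*{Reduction to random polynomials}

For the upper bounds we can assume that $M$ is divisible by all primes up to $p_0$. Indeed, split ${\cal S}(H)$ into classes modulo the enlarged $M$. In each class the Schinzel condition provides a suitable lift of $m_0$.

Fix $\theta>0$ and let $H^\theta\le x\le h\le H$. Let $P_i=P_i^0+MU_i$ be independent random polynomials of type $(h,\ell_i)$, with $P_i^0\equiv Q_i\bmod M$ and $\ell_i\le d_i$. We take all $\varpi_j$ equal to one function, which is supported in $[-2,2]$, is positive on $[-1,1]$, and has non-negative Fourier transform. We assume that there are numbers $c_i$ such that, with $N_i=c_ix^{d_i}$,
\begin{equation}\label{size}
|P_i(m)-c_im^{d_i}|\le c_im^{d_i}/2\ \text{ for all }m\ge x,\qquad\max(2H,hx^{\ell_i})<N_i\le hx^{\ell_i+1}.
\end{equation}

\begin{prop}\label{local}
Let $C$ be a large absolute constant, and suppose that $\min\ell_i\ge C$ or $x^C\le h$. Then the probability that $\bP\in{\cal S}(H)$ and $\bP$ has no solution in $[x,2x]$ is $O(H^\e\Theta)$, where $\Theta=1/x+x/h$. If $\min\ell_i\ge C$ and $x^2\le h$, then the same holds with $\Theta=x^{-2}$.
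\end{prop}

\noindent{\em Proof of} (i) {\em and} (ii). We can assume $H^{\e/2}\le X\le H$. Let $c_i$ be the leading coefficient of $P_i$, and put $K=100MH/\min c_i$. For every $Y\geq 1$, the proportion of tuples with $K\ge Y$ is $O(1/Y)$. So we discard those with $K>X/4$.

For (i), fix the $c_i$ and take $h=H$ and $\ell_i=d_i-1$. Let $P_i^0$ have leading coefficient $c_i$ and other coefficients in $[0,M)$. Then (\ref{size}) holds whenever $x\ge K$. Each tuple in ${\cal S}(H)$ with these leading coefficients has probability $\gg H^{-\sum d_i}$. Put $x_0=\min(X/2,H^{1/2})$. By the second bound of the proposition, the tuples with $K\le x_0$ contribute $O(H^\e x_0^{-2})$ to $E(X,H)$. The others lie in $O(\log H)$ ranges $x/2<K\le x$ with $H^{1/2}\le x\le X/2$. By the first bound, each range contributes
$$O(x^{-1}\cdot H^\e x/H)=O(H^{-1+\e}).$$

For (ii), take $x=X/2$, $h=H/x$ and $\ell_i=d_i$, so that $x^C\le h$ if $C_0\ge C+1$. Cut the box of coefficients into cubes of side $h$. In each cube that contains a tuple of ${\cal S}(H)$ with $K\le x$, take this tuple as $\bP^0$ and its leading coefficients as the $c_i$. Then (\ref{size}) holds, and we sum the first bound over the cubes. \hfill$\Box$

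\medskip

It remains to prove Proposition \ref{local}. Put $k=2$ for its first bound and $k=4$ for its second. In both cases
$$1/h\le x^{-k/2}\le\Theta,\qquad k\le\ell_i+1,\qquad N_i\ge x^C.$$
Let $R=x^{20/c}$. For each $N_i$, Proposition \ref{weight} gives $w_i$ and $f_i$ with $\|f_i\|_{U^3}\le x^{-20}$. Define $W$ by (\ref{W}). Fix a smooth $\varpi\ge0$ of integral $1$, supported in $[1,2^{1/\max d_i}]$, and put
$$\langle F\rangle_x=\frac Mx\sum_{m\equiv m_0\bmod M}\varpi(m/x)F(m).$$
For the $m$ occurring here we have $P_i(m)\in[N_i/2,3N_i]$, so $\Phi(P_i(m)/N_i)=1$.

For real numbers $Y_m$ we shall use the inequality
\begin{equation}\label{newton}
\Big(\sum_mY_m\Big)^k\le2\sum_{m_1,\ldots,m_k\ \rm distinct}Y_{m_1}\cdots Y_{m_k}+O(V^k),\qquad V^2=\sum_mY_m^2.
\end{equation}
Indeed, by Newton's identities the sum over distinct indices is $S^k+O(\sum_{j=2}^k|S|^{k-j}V^j)$, where $S=\sum Y_m$.

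\subsection*{Comparison with the model}

\begin{lem}\label{error}
We have $\E\big\langle W(\bP(m))-\prod_i\nu(P_i(m))\big\rangle_x^k\ll H^\e\Theta$.
\end{lem}
{\em Proof.} Expand the product over $i<j$ in $W$, and telescope $\prod w_i-\prod\nu$. By Minkowski's inequality we can treat each term separately. After conditioning on all but one or two of the $P_i$, a term is $O(H^\e)$ times $\langle F_m(\bP(m))\rangle_x$, where
$$F_m=\lambda_mf_i(y_i)\qquad\text{or}\qquad F_m=a_m(y_i)b_m(y_j)\leg{y_i}{y_j}.$$
Here $\lambda_m,a_m,b_m$ are real and bounded by $1$, and $a_m,b_m$ are supported on odd primes up to $6N_i,6N_j$, respectively.

Let $k=4$. Then (\ref{hyp}) holds with $K=x^3$. For distinct $m_1,\ldots,m_4$, Lemmas \ref{vN} and \ref{legendre} give $\E\prod_sF_{m_s}(\bP(m_s))\ll H^\e x^{-2}$. We conclude by (\ref{newton}).

Let $k=2$. We use the Fourier transform of the weights on the coefficients, as do Frei and Sofos \cite{FS}. Below, $i$ runs over the one or two remaining indices, and $V=\prod_ihx^{\ell_i}$. Let $G_m({\bf y})=F_m(\bP^0(m)+M{\bf y})$, restricted to a box $|y_i|\ll hx^{\ell_i}$ containing all values of ${\bf U}(m)$. Then
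\begin{equation}\label{G}
\int|\widehat G_m|^2\ll H^\e V,\qquad\sup|\widehat G_m|\ll H^\e Vx^{-18}.
\end{equation}
The second bound follows by completion from $\sup|\widehat F_m|\ll H^\e x^{-20}\prod N_i$. For $f_i$ this is a consequence of the $U^3$ bound. For the Legendre symbol it follows from Heath-Brown's bound $O((N_iN_j)^{1+\e}\min(N_i,N_j)^{-1/2})$ for bilinear sums with bounded coefficients \cite[Cor.~4]{HB}.

By Fourier inversion,
$$|\E\,G_m({\bf U}(m))G_{m'}({\bf U}(m'))|\le\frac12\iint\big(|\widehat G_m(\alpha)|^2+|\widehat G_{m'}(\beta)|^2\big)\,{\cal K}(\alpha,\beta)\,d\alpha\,d\beta,$$
where ${\cal K}(\alpha,\beta)=\E\,\ee(\beta\cdot{\bf U}(m')-\alpha\cdot{\bf U}(m))$. This kernel is non-negative by the choice of $\varpi_j$. By (\ref{atom}) we have $\int{\cal K}\,d\beta\le\Pr({\bf U}(m')=0)\ll1/V$. Moreover, ${\cal K}$ is negligible unless $\|\alpha_im^j-\beta_im'^j\|\le H^\e/h$ for all $j\le\ell_i$. Eliminating $\beta_i$ from consecutive conditions gives
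\begin{equation}\label{bohr}
\|(m-m')\alpha_im^j\|\le\eta:=3H^\e x/h\qquad(0\le j<\ell_i).
\end{equation}
Let $n_m(\alpha)$ be the number of $m'\in[x,2x]$ satisfying (\ref{bohr}) for all $i$. By symmetry,
\begin{equation}\label{schur}
\E\langle F_m(\bP(m))\rangle_x^2\ll\frac1{x^2V}\sum_m\int|\widehat G_m(\alpha)|^2n_m(\alpha)\,d\alpha+\frac1H.
\end{equation}
The set where $n_m(\alpha)\le20\eta x+3$ contributes $O(H^\e\Theta)$.

Suppose that $n_m(\alpha)>20\eta x+3$, and fix $i$. Let $J$ be the set of integers $|u|\le x$ with $\|u\alpha_im^j\|\le\eta$ for all $j<\ell_i$, and let $u_0=\max J$. For a fixed $j$, the elements of $J$ give more than $20\eta x+3$ lattice points $(u,v)$ in the parallelogram $|u|\le x$, $|u\alpha_im^j-v|\le\eta$. Its area is $4\eta x$, so these points are collinear by Pick's theorem. They include the origin, hence $u\alpha_im^j-v=u\zeta_j$ on $J$, where $|\zeta_j|\le\eta/u_0$.

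The least gap $q$ between elements of $J$ is at most $2u_0/(\#J-1)\le x$. Therefore
$$\|q\alpha_im^j\|\le\frac{2\eta}{\#J-1}\le\min\Big(\eta,\frac1{10x}\Big)\qquad(0\le j<\ell_i).$$
As $m\le2x$, each of these distances is exactly $m$ times the previous one. So $\|q\alpha_i\|\le\eta x^{1-\ell_i}$. The set of $\alpha$ having such a $q$ for each $i$ has measure $O(H^\e x^6/V)$. By (\ref{G}) it contributes $O(H^\e x^{-30})$ to (\ref{schur}). \hfill$\Box$

\subsection*{Moments of the model}

The moduli in $\nu$ can be much larger than $h$. The next lemma shows that failures of equidistribution are controlled by reducible polynomials.

\begin{lem}\label{level}
Let $P$ be one of the $P_i$, and let $m_1,\ldots,m_k\in[x,2x^3]$ be distinct. Summing over square-free $q_1,\ldots,q_k\le R$ coprime to $M$, we have
$$\sum_{\bf q}\Big|\E\prod_s\one_{q_s\mid P(m_s)}-\hE\prod_s\one_{q_s\mid P(m_s)}\Big|\ll H^\e/h.$$
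\end{lem}
{\em Proof.} Write $\ell=\ell_i$ and $h_1=h^{1-\e}$. Let $\Gamma_{\bf q}$ be the lattice of $F\in\Z[t]$ of degree at most $\ell$ with $q_s\mid F(m_s)$ for all $s$. As $k\le\ell+1$, such polynomials take arbitrary values at any $k$ distinct residues modulo a prime. So our event says that $U$ lies in a coset of $\Gamma_{\bf q}$, and the second expectation is the reciprocal of the index of $\Gamma_{\bf q}$.

Suppose that $\Gamma_{\bf q}$ has $\ell+1$ independent elements of height at most $h_1$. Then the non-zero vectors of its dual have length $\gg1/h_1$, and the difference is negligible by Poisson summation. Call the other ${\bf q}$ {\em bad}. If $x^C\le h$, then $R^4\le h_1$ and no ${\bf q}$ is bad. So assume $\ell\ge C$.

Put $b=\lfloor\ell/2\rfloor$, and let ${\cal B}$ be the set of integer polynomials of degree at most $b$ and height at most $h_1$. Fix the coefficients of $U$ in degrees above $b$, and cut the range of the others into cubes of side $h_1$. Each cube contains at most $\#(\Gamma_{\bf q}\cap{\cal B})$ points of a given coset. Hence every coset has probability
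$$O\big(\#(\Gamma_{\bf q}\cap{\cal B})/h_1^{b+1}\big).$$
The same bound then holds for the reciprocal of the index. The index is at most $R^4\le h_1^{b-1}$, so $\#(\Gamma_{\bf q}\cap{\cal B})\gg h_1^2$, and this set does not lie on a line.

Suppose that $\Gamma_{\bf q}\cap{\cal B}$ contains a polynomial $F$ of degree $b$ which is irreducible over $\Q$. Then it also contains some $G$ coprime to $F$. The polynomials $t^jF$ for $j\le\ell-b$ and $t^jG$ for $j<b$ lie in $\Gamma_{\bf q}$ and are independent. Thus ${\bf q}$ is not bad.

So for bad ${\bf q}$ the set $\Gamma_{\bf q}\cap{\cal B}$ consists of polynomials that are reducible or have degree less than $b$. Gelfond's inequality $|FG|\asymp|F||G|$ shows that ${\cal B}$ contains $O(h_1^{b+\e})$ such polynomials. If $F\in{\cal B}$ vanishes at exactly $j$ of the $m_s$, then it lies in $O(H^\e R^j)$ of the $\Gamma_{\bf q}$, by the divisor bound. For $j\ge1$, Gelfond's inequality bounds the number of such $F\ne0$ by $O((h_1/x^j)^{b+1-j})=O(h_1^bR^{-j})$. The zero polynomial is counted at most $R^4\le h_1^b$ times. Therefore
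$$\sum_{{\bf q}\ \rm bad}\#(\Gamma_{\bf q}\cap{\cal B})\ll H^\e h_1^b,$$
which proves the lemma. \hfill$\Box$

\medskip

Below, ${\bf r}=(r_1,\ldots,r_n)$ has square-free entries $r_i\le R$ coprime to $M$. We write $[{\bf r}]$ for their least common multiple, and $\xi_{\bf r}({\bf y})=\prod_i\xi_{r_i}(y_i)$.

\begin{lem}\label{model}
Let $1\le z\le x\le x'\le x^3$, and let $g=\sum_{[{\bf r}]>z}\lambda_{\bf r}\xi_{\bf r}$ with real $\lambda_{\bf r}\ll H^\e$. Then $\E\langle g(\bP(m))\rangle_{x'}^k\ll H^\e z^{-k/2}$.
\end{lem}
{\em Proof.} As in (\ref{div}), $g$ is a combination of the functions $\prod_i\one_{q_i\mid y_i}$, $q_i\le R$, with coefficients $O(H^\e)$. Since $0<P_i(m)\le H^{O(1)}$, we have $g(\bP(m))\ll H^\e$. By (\ref{newton}) it suffices to bound the contribution of distinct $m_1,\ldots,m_k$. Applying Lemma \ref{level} to each $P_i$ in turn, together with the divisor bound, we replace $\E$ by $\hE$ with an error $O(H^\e/h)$. It remains to bound
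\begin{equation}\label{prof}
x'^{-k}\sum_{m_1,\ldots,m_k\in[x',2x']}\ \sum_{[{\bf r}_1],\ldots,[{\bf r}_k]>z}\Big|\hE\prod_s\xi_{{\bf r}_s}(\bP(m_s))\Big|.
\end{equation}

The expectation factors over the primes. For each $p$, partition the indices $s$ with $p\mid[{\bf r}_s]$ into blocks according to $m_s\bmod p$. Different blocks are independent. A block with one element has mean zero, and any block has mean at most $2/p$ in absolute value.

For $B\subset\{1,\ldots,k\}$ with $\#B\ge2$, let $q_B\le R^n$ be the product of the primes for which $B$ is a block. A non-zero term of (\ref{prof}) has $[{\bf r}_s]=\prod_{B\ni s}q_B$ and is $O(H^\e\prod_Bq_B^{-1})$. Given the $q_B$, there are $O(H^\e)$ choices for the ${\bf r}_s$.

Let $u_s$ be the product of the $q_B$ with $s\in B$ and $s\ne\min B$. Define $u'_s$ in the same way with $\max B$. If the $m_s$ are chosen in increasing order of $s$, then $m_s$ is determined modulo $u_s$. So the proportion of possible tuples is $\ll\prod_s(1/u_s+1/x')$. The opposite order gives the same bound with $u_s'$. Since $u_su'_s\ge[{\bf r}_s]>z$, the geometric mean of the two bounds is $O(z^{-k/2})$. Summing over the $q_B$ costs a power of $\log H$. \hfill$\Box$

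\subsection*{Proof of Proposition \ref{local}}

Put $Z=\langle\sum_{\bf r}\xi_{\bf r}(\bP(m))\rangle_x$, so that $\langle\prod_i\nu(P_i(m))\rangle_x=(M/\varphi(M))^nZ$. By (\ref{atom}), the probability that $P_i(m)=P_j(m)$ for some $i\ne j$ and $m\in[x,2x]$ is $O(1/h)$. Outside this event, a tuple in ${\cal S}(H)$ with no solution in $[x,2x]$ has $\langle W(\bP(m))\rangle_x=0$. By Lemma \ref{error} and Markov's inequality, it is enough to show that Schinzel tuples satisfy
\begin{equation}\label{goal}
|Z|\ge(\log H)^{-O(1)}
\end{equation}
outside an event of probability $O(H^\e x^{-k/2})$.

Let $\fa(r)=\prod_{p\mid r}\fa(p)$ for square-free $r$ coprime to $M$, and $\fa(r)=0$ otherwise. For $r\le R$ this is the mean over $m\bmod r$ of $\sum_{[{\bf r}]=r}\xi_{\bf r}(\bP(m))$. By Poisson summation, $\langle\cdot\rangle_{x'}$ computes this mean with negligible error when $r\le x'^{1-\e}$. Put
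$$z=x^{1-\e},\qquad T=\sum_{r\le z}\fa(r),\qquad T'=\sum_{r\le z}\mu(r)\fa(r).$$
Lemma \ref{model} with $x'=x$ gives
\begin{equation}\label{ZT}
\E|Z-T|^k\ll H^\e x^{-k/2}.
\end{equation}

To bound $|T|$ from below we use $T'$ as a mollifier. Extracting the greatest common divisor $v$ of the two variables, we find
$$TT'=\sum_{v\le z}\mu(v)\fa(v)^2(1+S_v),\qquad
S_v=\sum_{\substack{u>1\\ \gcd(u,v)=1}}\fa(u)\sum_{\substack{u_1u_2=u\\ u_1,u_2\le z/v}}\mu(u_2).$$
The inner sum vanishes unless $z/v<u\le z^2$. So Lemma \ref{model}, with $x'=x^3$ and $z/v$ in place of $z$, gives $(\E|S_v|^k)^{1/k}\ll H^\e(v/z)^{1/2}$. By the inequalities of Minkowski and Markov,
$$\sum_{v\le z}v^{-7/4}|S_v|\le1/4$$
outside an event of probability $O(H^\e x^{-k/2})$.

For a Schinzel tuple we have $\fa(v)^2\le v^{-7/4}$, and $\fa(v)=0$ for $1<v\le p_0$. Outside the last event we therefore get $|TT'|\ge1-1/2-1/4$. Also $|T'|\le\prod_{p\le z}(1+|\fa(p)|)\le(\log H)^{O(1)}$. Hence $|T|\ge(\log H)^{-O(1)}$, and (\ref{goal}) follows from (\ref{ZT}) by Markov's inequality. This completes the proofs of Proposition \ref{local} and Theorem \ref{exc}. \hfill$\Box$

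\end{document}
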